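# The critical concentration of the dilute Heisenberg ferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Heisenberg ferromagnet on $\mathbb Z^d$, $d\ge3$, with randomly deleted sites or bonds, is spontaneously magnetized at low temperature whenever the concentration $p$ exceeds the percolation threshold. This holds for every quantum spin $S$ and for classical spins. The Curie temperature is at least $c(d,p)S^2$, and the magnetization tends to $S$ times the density of the infinite cluster as the temperature tends to zero. The proof treats the magnons as an ideal Bose gas in a random space, and finds a transient Sierpinski carpet inside that space.

## 1. Introduction

A ferromagnet stops ordering when too many of its atoms are replaced by nonmagnetic ones. In 1960 Elliott, Heap, Morgan and Rushbrooke [EHMR] argued that this happens at the same concentration for Ising and Heisenberg spins, whatever their size. In modern terms, that concentration should be the percolation threshold. A continuous symmetry makes the claim delicate, since an infinite cluster is not enough in two dimensions. So we ask:

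*Does every supercritical percolation cluster in three or more dimensions support Heisenberg ferromagnetism?*

The question has three parts.

- Is the Curie temperature positive for all $p>p_c$, even for spin $\frac12$?
- Does the order survive the classical limit?
- Does the whole infinite cluster take part in it?

We answer all three in the affirmative.

**Notations.** The letters $C,c$ denote positive constants whose values may vary. Diameters are taken in the sup norm, and $B(r)=[-r,r)^d\cap\mathbb Z^d$. For a kernel $D$ we write $D(f,g)=\sum_{x,y}f_xD(x,y)g_y$.

### 1.1 The dilute Heisenberg ferromagnet

Consider Bernoulli bond or site percolation on $\mathbb Z^d$ with parameter $p$, law $\mathbb P$ and threshold $p_c$. In the site model an edge is open if both ends are occupied. Let $\theta(p)$ be the probability that the open cluster of the origin is infinite.

Place a spin $\mathbf S_x$ of size $S\in\frac12\mathbb N$ at each site of a box $\Lambda$. The Hamiltonian is
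$$H_\Lambda=-\sum_{\{x,y\}\subset\Lambda\ \text{open}}\mathbf S_x\cdot\mathbf S_y-h\sum_{x\in\Lambda}S^3_x.\tag{1.1}$$
Spins on vacant sites are free and do not affect what follows. In the classical model the $\mathbf S_x$ are unit vectors in $\mathbb R^3$.

### 1.2 Statement of the problem

The quenched pressure and the spontaneous magnetization are
$$P(\beta,h)=\lim_{\Lambda\uparrow\mathbb Z^d}\frac{\mathbb E\log\operatorname{Tr}e^{-\beta H_\Lambda}}{\beta|\Lambda|},\qquad m^*(\beta)=\partial_hP(\beta,0+).$$
The *critical concentration* is the infimum of those $p$ for which $m^*(\beta)>0$ at some finite $\beta$. The magnetization of a finite cluster vanishes as $h\to0$, so $m^*\le S\theta(p)$. The problem is to prove a lower bound for every $p>p_c$.

### 1.3 Methodology

Our argument has a parallel in Chen's study of the Bose gas in Sierpinski carpets [Ch]. When the spectrum of an irregular space is out of reach, one writes the gas as a series of heat kernels, one for each winding in imaginary time. Transience of the space then bounds this series uniformly in the chemical potential.

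Magnons interact, but a determinant identity of OpenAI [O1, O2] expresses their propagator as such a series in a random time-periodic space. We show that this space contains a transient carpet as long as magnons are rare. Transience in turn keeps them rare, and continuity in $h$ closes the argument.

Two further tools are needed. A Gaussian-type correlation inequality reduces all estimates to the two-point function. A local equilibrium estimate shows that regions outside the carpet, about which we know nothing, cannot disorder the spins at its edge.

### 1.4 Main results

Let $d\ge3$, with either bond or site dilution.

- **Quantum spins (Theorem 6.1).** For $p>p_c$ and $\eta>0$ there is $\beta_0=\beta_0(d,p,\eta)$ such that, for every $S$,
$$S(\theta(p)-\eta)\le m^*(\beta)\le S\theta(p)\qquad\text{whenever }\beta S^2\ge\beta_0 .$$
- **Classical spins (Corollary 6.4).** The same holds for unit vectors, with $S$ replaced by $1$.

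In every case the critical concentration equals $p_c$. The closest earlier results are the following.

- For Ising spins the critical concentration is $p_c$; see Georgii [Ge] and Aizenman, Chayes, Chayes and Newman [ACCN]. Dario and Garban [DG] proved the same for the classical XY model. These proofs use correlation inequalities that are not available for three-component spins.
- For $p=1$, classical Heisenberg order was proved by Fröhlich, Simon and Spencer [FSS]. They use reflection positivity, which dilution destroys.
- For $p=1$, quantum Heisenberg order was proved in 2026 by OpenAI [O1].

We know of no earlier proof of order in (1.1), quantum or classical, for any $p<1$.

Section 2 collects known facts and Section 3 introduces the carpets. Section 4 compares magnons with an ideal Bose gas, and Section 5 establishes local equilibrium. The main results are proved in Section 6. Section 7 poses two problems.

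## 2. Established results on percolation and ferromagnets

### 2.1 Supercritical clusters

For $b\in\mathbb N$ and $z\in\mathbb Z^d$, the *$b$-block* $B_z$ is $bz+[0,b)^d$. Put $B_z^*=bz+[-b,2b)^d$. The block is *good* if it contains an open path of diameter at least $b/2$, and all such paths in $B_z^*$ lie in one component $V_z$ of the open graph on $B_z^*$.

**Theorem 2.1** ([Pi, PP], using [GM]). *If $d\ge3$ and $p>p_c$, a $b$-block is good with probability at least $1-Ce^{-cb}$.*

If $z,z'$ are adjacent and good, then $V_z\cap V_{z'}\ne\emptyset$. If $z$ is good, then $V_z$ contains every vertex of $B_z$ whose open cluster has diameter at least $3b$.

### 2.2 The loop representation

Put $q=2S$, $n_x=S-S_x^3$ and $H_{xy}=S^2-\mathbf S_x\cdot\mathbf S_y$. Up to a constant, (1.1) is a special case of
$$H=\sum_eJ_eH_e+\sum_xh_xn_x,\qquad 0\le J_e\le1,\quad h_x\ge0,\tag{2.1}$$
where $e$ runs over the nearest-neighbour edges of $\Lambda$.

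Replace each site by $q$ spin-$\frac12$ *slots*, with operators $s_i^\pm$ and $n_i=s_i^-s_i^+$. Let $\Pi$ symmetrize the slots at each site, and let $T_{ij}$ exchange two slots. Then
$$H_{xy}=\tfrac12\sum_{i\in x,\,j\in y}(1-T_{ij}),\qquad 0\le H_{xy}\le q(n_x+n_y).$$
We write $\langle X\rangle=Z^{-1}\operatorname{Tr}(\Pi e^{-\beta H}X)$ and $X(t)=e^{tH}Xe^{-tH}$. In products, times lie in $[0,\beta]$ and are nonincreasing from left to right.

Following Tóth [To] and Nachtergaele [Na], put Poisson marks of rate $J_e/2$ on $[0,\beta)$ for each pair of slots over $e$. Each mark exchanges two lines. At time $\beta$, which is identified with $0$, the slots of each site are permuted uniformly. Denote this law by $\mathbf E_0$. The lines close into cycles $\mathfrak c$, and
$$Z=\mathbf E_0\prod_{\mathfrak c}(1+\zeta_{\mathfrak c}),\qquad \zeta_{\mathfrak c}=\exp\Big(-\int_{\mathfrak c}h\,dt\Big).$$
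The two terms correspond to colouring a cycle up or down. Inserting $s^-$ turns a line down, and inserting $s^+$ turns it up. In particular all correlations of these operators are nonnegative.

Let $\mathbf E$ be the law weighted by $\prod(1+\zeta_{\mathfrak c})$. Since $\partial_{J_e}Z\le0$, the mean number of marks over an edge under $\mathbf E$ is at most $\beta q^2/2$.

We use three normalized observables:
$$\nu_x=\frac{\langle n_x\rangle}{q},\qquad\gamma(x,y)=\frac{\langle S_x^-S_y^+\rangle}{q^2},\qquad\pi(x,y)=\frac{\langle H_{xy}\rangle}{q^2}\quad(x\ne y).$$
Set $\pi(x,x)=0$. The colouring shows that $\nu_x\le\frac12$, and that $\nu_x\le e^{-\beta h}$ in a uniform field $h$. If $x,y$ are joined by a self-avoiding path $\Gamma$ with $k$ edges, then
$$\pi(x,y)\le4k\sum_{e\in\Gamma}\pi(e),\qquad|\nu_x-\nu_y|\le4\sqrt{\pi(x,y)}.\tag{2.2}$$
Indeed, for $\Omega=(\Pi e^{-\beta H}/Z)^{1/2}$ we have $\|(1-T_{ij})\Omega\|_{\rm HS}^2=4\pi(x,y)$ when $i\in x$, $j\in y$. The first bound follows by writing $T_{ij}$ as a product of exchanges along $\Gamma$, each used at most twice; compare [CGS]. The second follows from $n_j=T_{ij}n_iT_{ij}$.

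### 2.3 The Duhamel function

Let $S^\pm(f)=\sum_xf_xS_x^\pm$ and
$$D(x,y)=\int_0^\beta\langle S_x^+(t)S_y^-\rangle\,dt .$$
This kernel is symmetric, positive semidefinite and entrywise nonnegative. The equation of motion is
$$[H,S_x^+]=\sum_yJ_{xy}\big(S(S_y^+-S_x^+)+n_yS_x^+-n_xS_y^+\big)-h_xS_x^+.\tag{2.3}$$
Summing over $x$ and integrating in time gives the Ward identity
$$\sum_xh_xD(x,y)=2\langle S_y^3\rangle\le q.\tag{2.4}$$

For $f\ge0$ the Falk–Bruch inequality [FB] implies
$$q^2\gamma(f,f)\le\beta^{-1}D(f,f)+\sqrt{D(f,f)\,\kappa(f)},\tag{2.5}$$
where
$$\kappa(f)=\langle[S^+(f),[H,S^-(f)]]\rangle\le Cq^2\sum_{\{x,y\}}J_{xy}|f_x^2-f_y^2|+q\sum_xh_xf_x^2 .$$
This form follows from the spectral representation, the bound $\omega/(e^{\beta\omega}-1)\le\beta^{-1}+|\omega|$, and Cauchy–Schwarz.

## 3. Transience of Sierpinski carpets

Fix $d\ge3$ and integers $l\ge4$, $N\ge1$. A *cube of level $k$* is a set $l^kw+[0,l^k)^d\subset[0,l^N)^d$ with $w\in\mathbb Z^d$. For $k\ge1$ it has $l^d$ children of level $k-1$.

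Start from the cube of level $N$, and repeatedly discard at most two children of every retained cube. We call the remaining set $W$ of points a *carpet*. It is a Sierpinski carpet whose pattern may vary from cell to cell, and a simple instance of the perforated lattices of [Sa]. For $F\ge0$ define
$$\|F\|_*^2=\sum_{k=0}^N4^{-k}\sum_{Q\text{ of level }k}F(Q)^2,\qquad F(Q)=\sum_{z\in Q}F_z .$$

**Lemma 3.1.** *There are $l=l(d)$ and $C=C(d)$ such that every carpet $W$ is connected and satisfies, for all $F\ge0$ and $v:W\to\mathbb R$,*
$$\sum_{z\in W}F_zv_z\le C\|F\|_*\Big(\sum_{z\sim z'\in W}(v_z-v_{z'})^2+2^{-N}\sum_{z\in W}v_z^2\Big)^{1/2}.$$

*Proof.* Consider the graph of retained children of one retained cube, or of two adjacent ones. A lattice cube of side at least $2$ stays connected when two vertices are removed, because $d\ge3$. Among any five edges across a common face, at most four lose an endpoint. So this graph is connected, and vertices at distance at most $3$ are joined in it by paths of bounded length.

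Give each discarded child the value of a retained neighbour. This multiplies the Dirichlet energy by at most a constant depending only on $d$. Hence the graph has Poincaré constant at most $C_dl^2$, as the full box does.

Define $v_Q$ recursively as the mean over the retained children of $Q$. Let $\mathcal D_k=\sum(v_Q-v_{Q'})^2$, summed over adjacent retained cubes of level $k$. Writing $Q^+$ for the parent of $Q$, the Poincaré inequality gives
$$\sum_{Q\text{ of level }k}(v_Q-v_{Q^+})^2\le C_dl^2\mathcal D_k,\qquad\mathcal D_{k+1}\le C_dl^{2-d}\mathcal D_k .$$
Choose $l$ so that $\mathcal D_k\le16^{-k}\mathcal D_0$. We may assume that $F$ is supported in $W$. Then
$$\sum_zF_zv_z=\sum_{k<N}\ \sum_{Q\text{ of level }k}F(Q)(v_Q-v_{Q^+})+F(W)\,v_{\rm top}.$$
The $k$th term is at most $C2^{-k}\|F\|_*\mathcal D_0^{1/2}$. Finally, $F(W)\le2^N\|F\|_*$ and $v_{\rm top}^2\le8^{-N}\sum v_z^2$. ∎

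From now on $l$ is fixed. We count obstructions by binary trees, as in [Ra]. A *binary set* in a cube of level $k$ is obtained by choosing two children, then two children of each, and so on down to level $0$. A given cube has at most $l^{2d\cdot2^k}$ binary sets $Y$, and each satisfies
$$|Y|=2^k,\qquad\|1_Y\|_*^2\le\sum_{j\le k}2^{k-j}+\sum_{j>k}4^{k-j}\le3\cdot2^k.\tag{3.1}$$

## 4. Magnons as an ideal Bose gas

### 4.1 A Gaussian-type inequality

Stable polynomials [BBL] were applied to pinned cycles in [O1]. We apply them to the correlation functions of the Gibbs state itself.

**Proposition 4.1.** *Let $X$ be a time-ordered product of $k$ operators $s^+$ and $k$ operators $s^-$. Let $G_{jj'}$ be the expectation obtained by keeping only the $j$th $s^+$ and the $j'$th $s^-$. Then*
$$\langle X\rangle\le\prod_j\sum_{j'}G_{jj'}\qquad\text{and}\qquad\langle X\rangle\le\prod_{j'}\sum_jG_{jj'} .$$

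*Proof.* A polynomial is *stable* if it does not vanish when all its variables have positive imaginary part. Being stable or identically zero is preserved by products, identification of variables, differentiation, real specialization, and limits of bounded degree.

To an operator $O$ on a set $I$ of slots, attach the symbol $\sum_{A,B\subset I}O(A,B)u^Av^{I\setminus B}$. Here $A$ and $B$ are the outgoing and incoming down slots. The symbols of $e^{-\tau n_i}$, $1+as_i^+$ and $w+s_i^-$ are
$$e^{-\tau}u+v,\qquad u+v+a,\qquad uvw\,(u^{-1}+v^{-1}+w^{-1}).$$
They are stable, with $a$ and $w$ counted as variables. For $\tau\in[0,1]$, the symbol of $1-\tau+\tau T_{ij}$ is a partial symmetrization of $(u_i+v_i)(u_j+v_j)$. It is stable by [BBL, Theorem 4.20].

To join an outgoing leg $u$ to an incoming leg $v$, one sets $u=v$ and differentiates at $0$. So products and traces preserve stability. Both $e^{-tH}$ and $\Pi$ are limits of products of the operators above.

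Now replace the $j$th $s^+$ in $X$ by $1+a_js^+$, and the $j$th $s^-$ by $w_j+s^-$. The expectation $R(a,w)$ is stable and has nonnegative coefficients. By conservation of $\sum n_i$, the polynomial $R(a,1)$ has constant term $1$, linear coefficients $g_j=\sum_{j'}G_{jj'}$, and top coefficient $\langle X\rangle$.

For positive $a$, the polynomial $\tau\mapsto R(\tau a,1)$ has only negative real roots. The arithmetic–geometric mean inequality therefore gives
$$\langle X\rangle\prod_ja_j\le\Big(\frac1k\sum_jg_ja_j\Big)^k .$$
Take $a_j=(g_j+\delta)^{-1}$ and let $\delta\downarrow0$. For the second bound, use $w_1\cdots w_kR(1,1/w)$ in the same way. ∎

**Corollary 4.2.** *For all sites $x,y$,*
$$\nu_x\le4\pi(x,y)+10\gamma(x,y).\tag{4.1}$$

*Proof.* Take distinct slots $i\in x$, $j\in y$, and put $g=\langle s_i^-s_j^+\rangle\le\frac12$. Proposition 4.1 and $\nu\le\frac12$ give
$$\langle n_in_j\rangle\le(\nu_x+g)(\nu_y+g)\le\tfrac14(\nu_x+\nu_y)+\tfrac32g .$$
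Since $\pi(x,y)=\frac12\langle1-T_{ij}\rangle=\frac12(\nu_x+\nu_y)-\langle n_in_j\rangle-g$, we obtain $\nu_x+\nu_y\le4\pi(x,y)+10g$. If $x\ne y$, then $g=\gamma(x,y)$. If $x=y$ and $q\ge2$, then $g\le2\gamma(x,x)$. If $x=y$ and $q=1$, then $\nu_x=\gamma(x,x)$. ∎

### 4.2 The winding series

Let the field $h>0$ be uniform. Write $1+\zeta_{\mathfrak c}=2\zeta_{\mathfrak c}+(1-\zeta_{\mathfrak c})$. Accordingly, declare each cycle *frozen* with probability $2\zeta_{\mathfrak c}/(1+\zeta_{\mathfrak c})$, independently. Slots not occupied by a frozen line are *free*.

Given the frozen trajectories, repeated periodically, define a Markov walk on the free slots:

- it jumps to each free slot across an edge $e$ at rate $J_e/2$;
- when a frozen line jumps onto it, it moves to the vacated slot;
- at times in $\beta\mathbb Z$, it moves to a uniformly chosen free slot of its site.

Let $\mathsf K_{s,t}$ be its heat kernel multiplied by $e^{-h(t-s)}$. For a function $f\ge0$ of the site, put
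$$u_s=\int_s^\infty\mathsf K_{s,t}f\,dt=\sum_{k\ge0}\mathsf K_{s,s+\beta}^{\,k}\int_s^{s+\beta}\mathsf K_{s,t}f\,dt,\tag{4.2}$$
with $u_s=0$ on frozen slots. This is the winding series of an ideal Bose gas with fugacity $e^{-\beta h}$, as in [Ch, Section 5]. Its energy is
$$\mathcal E_s=\tfrac12\sum_{\{i,j\}\text{ free}}J_{ij}\big(u_s(i)-u_s(j)\big)^2+h\sum_iu_s(i)^2 .$$

The next statement adapts the next-pin formula of [O1, O2] to a magnetic field. The determinant argument is theirs.

**Proposition 4.3.** *For $s\in(0,\beta)$, a slot $i\in x$, and a set $I\not\ni i$ of slots,*
$$\mathbf E\,u_s(i)=q^{-1}D(f,\delta_x),\tag{4.3}$$
$$\mathbf E\big[u_s(i);\ I\text{ frozen at time }s\big]\le2^{|I|}\int_0^\beta\Big\langle S^+(f)(t)\,s_i^-\prod_{j\in I}n_j\Big\rangle dt.\tag{4.4}$$
*Moreover, $\beta^{-1}\mathbf E\int_0^\beta\mathcal E_s\,ds\le D(f,f)$.*

*Proof.* Define $\tilde u$ by (4.2), with $\mathsf K$ replaced by the discounted permutation matrices $\mathsf U$ of the actual free lines. If $(i,s)$ lies on a free cycle $\mathfrak c$, then $(1-\zeta_{\mathfrak c})\tilde u_s(i)$ is the integral of $e^{-ht}f$ once around $\mathfrak c$. This is the weight that $\mathfrak c$ receives in $\int\langle S^+(f)(t)s_i^-\rangle dt$. The position of the symmetrization is immaterial, since $\Pi$ commutes with $H$ and $S^+(f)$.

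This proves (4.3) for $\tilde u$. It also proves (4.4) for $\tilde u$, because a cycle has weight $2\zeta_{\mathfrak c}$ when frozen and $\zeta_{\mathfrak c}$ when down.

We claim that $u$ is the conditional expectation of $\tilde u$ given the frozen trajectories. Under $\mathbf E_0$, given the trajectories of a fixed set of lines, the marks between the other lines are Poisson and the remaining permutations are uniform. So the conditional law of the free lines is this law weighted by
$$\prod_{\mathfrak c\text{ free}}(1-\zeta_{\mathfrak c})=\det(1-\mathsf U_{s,s+\beta})=\det\begin{pmatrix}1&-\mathsf U_{s,t}\\-\mathsf U_{t,s+\beta}&1\end{pmatrix}.$$
By Cramer's rule, this determinant times an entry of $(1-\mathsf U_{s,s+\beta})^{-1}\mathsf U_{s,t}$ is a cofactor of the block matrix.

Approximate the Poisson marks and uniform permutations by independent Bernoulli exchanges. Switching one exchange changes the block matrix by rank one, so every minor is affine in that switch. Hence the expectation of a minor is the same minor with $\mathsf U$ replaced by its mean $\mathsf K$. Taking the ratio proves the claim.

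Between jumps of the frozen lines,
$$\tfrac12\partial_s\|u_s\|_2^2=\mathcal E_s-\sum_if_iu_s(i).$$
Those jumps preserve $\|u_s\|_2$, and the symmetrization gives $\|u_{\beta-}\|_2\le\|u_{0+}\|_2$. Integrate over a period and use (4.3). ∎

### 4.3 From the Duhamel function to equal times

For large spin, (2.5) shows that $\gamma$ is small when $D$ is bounded. For small spin we need the following substitute.

**Lemma 4.4.** *Consider (1.1) with $0\le h\le q$. Let $m\ge2$, and suppose that $\nu\le1/(8m)$ within distance $m$ of $x$ in the open graph. If $\beta$ exceeds a constant depending only on $m$, then*
$$\gamma(x,y)\le24d\,m^{-1/2}D(x,y)\qquad\text{for all }y .$$

*Proof.* Put $\delta=1/(8m)$, $v_t(w)=\langle S_w^+(t)S_y^-\rangle$ and $\bar v=\int_0^\beta v_t\,dt$. For neighbours $w,w'$ within distance $m$ of $x$, the second bound of Proposition 4.1 gives
$$0\le\langle(n_wS_{w'}^+)(t)S_y^-\rangle\le2\delta q\,\big(v_t(w)+v_t(w')\big).$$
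Let $\rho=4dq$ and $\mathsf M=1+(S\Delta-h)/\rho$, where $\Delta$ is the Laplacian of the open graph. The diagonal entries of $\mathsf M$ are at least $\frac12$, and its entries along open edges equal $1/(8d)$. So (2.3) yields, within distance $m-1$ of $x$,
$$(1-4\delta)\rho\,\mathsf Mv_t\le\partial_tv_t+\rho v_t\le(1+4\delta)\rho\,\mathsf Mv_t .$$

We have $v_0-v_\beta=2\langle S_y^3\rangle\delta_y\ge0$. In the same region the lower inequality therefore gives $\mathsf M\bar v\le(1-4\delta)^{-1}\bar v$. It also gives $v_0\le2\rho\bar v$ when $\beta\rho\ge1$.

Iterating the upper inequality $m$ times, we find that $(1+4\delta)^{-m}v_\beta(x)$ is at most
$$\int_0^\beta\frac{\rho(\rho t)^{m-1}e^{-\rho t}}{(m-1)!}\,\mathsf M^mv_{\beta-t}(x)\,dt+\sum_{j<m}\frac{(\rho\beta)^je^{-\rho\beta}}{j!}\,\mathsf M^jv_0(x).$$
The gamma density is at most $\rho m^{-1/2}$. For large $\beta$, the Poisson weights sum to at most $\frac12m^{-1/2}$. Since $\big(\frac{1+4\delta}{1-4\delta}\big)^m\le3$, we conclude that $q^2\gamma(x,y)=v_\beta(x)\le6\rho m^{-1/2}D(x,y)$. ∎

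## 5. Local equilibrium in the percolation cluster

The hypothesis of Lemma 4.4 involves sites outside the carpet. To verify it, we show that neighbouring spins align at low temperature whatever the distant environment is. In this section constants may depend on $S$, and $\Phi(H)=-\beta^{-1}\log Z$.

### 5.1 Screening by a weak field

**Lemma 5.1.** *Fix $\alpha\in(0,1)$. Let $r$ be large and $\beta\ge r^2$. In (2.1), let $\mathcal C$ be a union of components of the graph $\{J_e>0\}$, and suppose that $h_x\ge r^{2\alpha-2}$ on $\mathcal C\cap B(2r)$. Then increasing the fields on $\mathcal C\cap B(r)$, by any amounts, raises $\Phi$ by at most $1/r$.*

*Proof.* Let $k=\lceil2(d+2)/\alpha\rceil$. For $0\le j\le k$ put
$$A_j=\mathcal C\cap B(r+jr/k),\qquad\Sigma_j=\mathbf E\sum_{\mathfrak c\text{ meets }A_j}\log(1+\zeta_{\mathfrak c}).$$
By Jensen's inequality, $\Phi$ increases by at most $\Sigma_0/\beta$. A cycle meeting $A_j$ either stays there or uses a mark on an edge leaving $A_j$. So the mean number of such cycles is at most $C\beta r^d$, and so is $\Sigma_j$.

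*Fast crossings.* Choose $t\in[r^{2-\alpha},2r^{2-\alpha}]$ with $\beta/(2t)\in\mathbb N$. Partition the time circle into windows of length $2t$ in two ways, shifted by $t$. Fix $j<k$, and let $O$ be the part of $A_{j+1}$ in the outermost layer of its box.

Within a window, a line becomes *active* whenever it is in $A_j$. When an active line reaches $O$, we count a crossing and deactivate it. Let $Y$ and $Y'$ be the total counts for the two partitions.

A cycle meeting $A_j$ either makes a crossing or spends time at least $t$ in $A_{j+1}$. In the latter case $\zeta_{\mathfrak c}\le e^{-r^\alpha}$. Hence
$$\Sigma_j\le\mathbf E(Y+Y')+C\beta r^de^{-r^\alpha}.\tag{5.1}$$

*An exponential moment.* Let $a=r^{\alpha/2}$. Consider the site walk with rates $qJ_e/2$, started from $x$ at time $s$. Let $\phi_s(x)$ be the probability that it reaches $O$ before $A_j$ and before the window ends.

The heat kernel of this walk at time $\tau$ is at most $\exp(-\vartheta|x-y|_\infty+C\tau\vartheta^2)$ for $0\le\vartheta\le1$ [Da]. The hitting probability is at most a constant times the mean time spent in $O$ during an interval of length $2t+1$. Taking $\vartheta=cr/t$ gives $\phi\le Ce^{-cr^\alpha}$ at sites adjacent to $A_j$.

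Put $w=1+(e^a-1)\phi$. Under $\mathbf E_0$, consider
$$X_s=e^{a\,\#\{\text{crossings in this window up to }s\}}\prod_{i\text{ active}}w_s(i).$$
Between $A_j$ and $O$, the function $w$ solves the backward heat equation. It equals $1$ on $A_j$ and $e^a$ on $O$. So the relative drift of $X_s$ has only two kinds of terms.

- Two adjacent active slots outside $A_j$ contribute $-\frac12J_e(w_i/w_{i'}+w_{i'}/w_i-2)\le0$. This is Liggett's comparison with independent walks [Lg].
- A slot $i\notin A_j$ and an adjacent slot of $A_j$ contribute at most $\frac12(w_i-1)$.

Permutations within a site do not change $X_s$. Distinct windows use independent marks. Therefore $\log\mathbf E_0e^{aY}\le C\beta e^{-cr^\alpha}$, for any fixed permutations at time $\beta$.

*Entropy.* Condition on those permutations and on all marks except those on edges inside $A_{j+1}$. This determines the cycles that miss $A_{j+1}$. The remaining marks determine $Y$. Their density with respect to the Poisson law is at most $\prod_{\mathfrak c\text{ meets }A_{j+1}}(1+\zeta_{\mathfrak c})$, since the normalizing constant is at least $1$.

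Their mean relative entropy is thus at most $\Sigma_{j+1}$, and the entropy inequality gives
$$a\,\mathbf EY\le\Sigma_{j+1}+C\beta e^{-cr^\alpha}.$$
The same holds for $Y'$. By (5.1), $\Sigma_j\le2r^{-\alpha/2}\Sigma_{j+1}+C\beta e^{-cr^\alpha}$. After $k$ steps, $\Sigma_0\le C\beta r^{-2}$. ∎

### 5.2 Alignment of neighbouring spins

Let $M=8d^2$. For a large integer $b$, put $r=b^M$ and $\lambda=b/r^2$. Let $\mathcal C$ be the set of vertices whose open cluster has diameter at least $3b$. Let $\mathcal G$ be the event that all $b$-blocks in $B(3^Mr)$ are good. By Theorem 2.1, $\mathbb P(\mathcal G)\to1$ as $b\to\infty$.

**Proposition 5.2.** *Suppose that $\mathcal G$ holds, $\Lambda\supset B(3^{M+1}r)$ and $\beta\ge r^{d+1}$. Then (1.1), with $0\le h\le\lambda$, satisfies*
$$\sum_{e\subset\mathcal C\cap B(r),\ e\text{ open}}\pi(e)\le C/r .$$

*Proof.* For $0\le j\le M$, let class $j$ consist of the Hamiltonians (2.1) with $J_e\in[2^{-j},1]$ on open edges, $J_e=0$ on closed edges, and $h_x\le(j+1)\lambda$. Let $E_j$ be the supremum over this class of $\sum\pi(e)$, summed over the open edges in $\mathcal C\cap B(3^jr)$.

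Take $H$ in class $j<M$. Obtain $H'$ by halving the couplings on those edges. Let $N_1$ and $N_2$ be the sums of $n_x$ over $\mathcal C\cap B(3^jr)$ and $\mathcal C\cap B(2\cdot3^jr)$. Then $H\le H'+\lambda N_2+dqN_1$. By concavity and monotonicity of $\Phi$, and Lemma 5.1 with $2\alpha=1/M$,
$$\langle H-H'\rangle_H\le\Phi(H)-\Phi(H')\le\frac1r+\int_0^\lambda\langle N_2\rangle_{H'+\mu N_2}\,d\mu.\tag{5.2}$$
Each $H'+\mu N_2$ lies in class $j+1$. We now estimate $\langle N_2\rangle$ in its Gibbs state.

Tile $B(2\cdot3^jr)$ by boxes of side $\ell=r/b^{3d}$. Let $A$ be the intersection of $\mathcal C$ with one of them. Every block meets $\mathcal C$, so $|A|\ge(\ell/b)^d$. Averaging (4.1) gives
$$\sum_{x\in A}\nu_x\le\frac4{|A|}\sum_{x,y\in A}\pi(x,y)+\frac{10}{|A|}\gamma(1_A,1_A).\tag{5.3}$$

Join $x,y\in A$ through the sets $V_z$, along the path of blocks that adjusts one coordinate at a time. These paths have length at most $C(\ell/b)b^d$. Each edge is used by at most $C(\ell/b)^{d+1}b^{2d}$ of them. By (2.2), the first terms in (5.3), summed over all boxes, are at most $C\ell^2b^{3d}E_{j+1}$.

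For the second term, (2.4) gives $D(1_A,1_A)\le q|A|/\mu$. Also $\kappa(1_A)\le C\ell^{d-1}$, since open edges leaving $A$ leave its box and all fields are at most $1/\ell$. By (2.5) and $\gamma\le1$,
$$\frac{\gamma(1_A,1_A)}{|A|}\le\min\Big(|A|,\frac C{\beta\mu}\Big)+C\Big(\frac{\ell^{d-1}}{|A|\mu}\Big)^{1/2}\le C\Big(\frac{b^d}{\ell\mu}\Big)^{1/2}.$$
Here we bounded the minimum by the geometric mean and used $\beta\ge r^{d+1}$.

There are at most $Cb^{3d^2}$ boxes. After integration in $\mu$, these terms contribute at most $Cb^{3d^2+2d+1/2}r^{-3/2}\le C/r$. Since $\lambda\ell^2b^{3d}=b^{1-3d}$, (5.2) becomes
$$E_j\le C\big(b^{1-3d}E_{j+1}+1/r\big).$$
Iterate $M$ times and use $E_M\le Cr^d$. This gives $E_0\le C(r^{1-2d}+1/r)$. ∎

**Corollary 5.3.** *Fix $S$, $m$ and $K_1$, and let $b$ be large. Assume the hypotheses of Proposition 5.2, but allow any $h\ge0$. If $x\in\mathcal C\cap B(r/2)$ and $D(x,x)\le K_1$, then $\nu\le1/(8m)$ within distance $m$ of $x$ in the open graph.*

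*Proof.* If $h>\lambda$, use $\nu\le e^{-\beta\lambda}$. Otherwise Proposition 5.2 and (2.2) give $\pi(x,y)\le Cr^{-1/2}$ for all $y$ within graph distance $k=\lfloor\sqrt r\rfloor$ of $x$.

The graph balls $\Gamma_j$ about $x$ satisfy $|\Gamma_k|\le(2k+1)^d$. So $|\Gamma_{j+1}|\le(2k+1)^{d/k}|\Gamma_j|$ for some $j<k$. Put $f=1_{\Gamma_j}/|\Gamma_j|$ and $\psi(t)=\langle S^+(f)(t)S_x^-\rangle$.

Edges inside $\Gamma_j$ do not contribute to $[H,S^+(f)]$. Hence $|\psi'|\le C(k^{-1}\log k+\lambda)$, which tends to $0$ as $b\to\infty$. By Cauchy–Schwarz, $\int_0^\beta\psi^2dt\le CD(x,x)\le CK_1$. Since $\beta\ge r^{d+1}$, these bounds force $q^2\gamma(f,\delta_x)=\psi(\beta)\to0$, uniformly.

Averaging (4.1) against $f$ gives $\nu_x\to0$. The second bound in (2.2) finishes the proof. ∎

## 6. Spontaneous magnetization in the percolation cluster

**Theorem 6.1.** *Let $d\ge3$, $p>p_c$ and $\eta>0$. There is $\beta_0=\beta_0(d,p,\eta)$ such that, for every $S$ and every $\beta\ge\beta_0/S^2$,*
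$$P(\beta,h)-P(\beta,0)\ge hS(\theta(p)-\eta)\qquad\text{for }0\le h\le2S.\tag{6.1}$$
*In particular $S(\theta(p)-\eta)\le m^*(\beta)\le S\theta(p)$.*

We choose a block size $L$ first, then constants $K_0$ and $\varepsilon$, then $b$, and finally $\beta_0$. None depends on $S$ or $N$. Below, $C_L$ depends only on $L$ and $d$.

### 6.1 A carpet in the cluster

Identify the point $z$ of Section 3 with the $L$-block $B_z$. From now on $V_z$ refers to these blocks. Let $k_0$ be the largest integer with $Ll^{k_0}\le r/4$. Call a cube *defective* in any of these cases:

- it has level $0$ and its block is not good;
- at least two of its children are defective;
- it has level $k_0$ and lowest corner $w$, and the translate of $\mathcal G$ by $Lw$ fails.

Let $W$ be the set of points lying in no defective cube. If nonempty, $W$ is a carpet in which each retained cube loses at most one child.

A defective cube of level $k<k_0$ contains a binary set of blocks that are not good. At least $3^{-d}2^k$ of these events are independent. So the cube is defective with probability at most
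$$\big(l^{2d}(Ce^{-cL})^{3^{-d}}\big)^{2^k}.$$
Choose $L$ so that these numbers, summed over all $k\ge0$, total at most $\eta/4$.

At level $k_0$, the probability of a defect then tends to $0$ as $b\to\infty$. Measured in cubes of that level, the range of dependence is bounded uniformly in $b$. The same count, started from level $k_0$, shows that the levels $k\ge k_0$ contribute at most $\eta/4$ for large $b$. Thus
$$\mathbb P(z\notin W)\le\eta/2\qquad\text{for all }z\in[0,l^N)^d.\tag{6.2}$$

Let $N$ be large, and let $\Lambda$ be the box $[0,Ll^N)^d$ enlarged by $3^{M+1}r$ on each side. Fix a configuration with $W\ne\emptyset$. Since $W$ is connected and large, $V_z\subset\mathcal C$ for every $z\in W$.

### 6.2 A bound on the magnon density

For $F\ge0$ on $W$, put $f_F=\sum_{z\in W}F_z1_{V_z}$. Define
$$K(h)=\sup_{F\ne0}\frac{D(f_F,f_F)}{\|F\|_*^2},\qquad\sigma(h)=\sup_{F\ne0}\frac{\gamma(f_F,f_F)}{\|F\|_*^2}.$$
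Both are continuous in $h$. We work in the range $q2^{-N}\le h\le q$.

**Lemma 6.2.** *There are $K_0$ and $\varepsilon\in(0,\eta/56)$, depending only on $d,L,\eta$, such that $K(q)\le K_0$, and such that $\sigma(h)\le\varepsilon$ implies $K(h)\le K_0$.*

*Proof.* At $h=q$, (2.4) and the Schur test give $D(f_F,f_F)\le\|f_F\|_2^2\le C_L\|F\|_*^2$.

Now assume $\sigma(h)\le\varepsilon$, and apply Proposition 4.3 with $f=f_F$. At time $s$, let $k_x$ be the number of free slots at $x$, and put $U_x=\sum_{i\in x}u_s(i)$. Then
$$D(f,f)=\frac1\beta\,\mathbf E\int_0^\beta\sum_{z\in W}F_z\sum_{x\in V_z}U_x\,ds.\tag{6.3}$$
Call $x$ *depleted* if $k_x<q/2$. Call $z\in W$ *spoiled* if $V_z$ contains a depleted site. Call a larger cube spoiled if at least two of its children are. Let $W_s$ be the set of points of $W$ lying in no spoiled cube. It is empty or a carpet, since each retained cube loses at most one further child.

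*Terms with $z\in W_s$.* Put $\bar u_x=U_x/k_x$ and $v_z=q\max_{V_z}\bar u$. By Jensen's inequality,
$$\mathcal E_s\ge\tfrac12\sum_{\{x,y\}\text{ open}}k_xk_y(\bar u_x-\bar u_y)^2+h\sum_xk_x\bar u_x^2 .$$
For adjacent $z,z'\in W_s$, the set $V_z\cup V_{z'}$ is connected and has no depleted site. Since $h\ge q2^{-N}$, it follows that
$$\sum_{z\sim z'\in W_s}(v_z-v_{z'})^2+2^{-N}\sum_{z\in W_s}v_z^2\le C_L\mathcal E_s .$$
Also $U_x\le v_z$ on $V_z$. By Lemma 3.1 and the energy bound of Proposition 4.3, these terms contribute at most
$$C_L\|F\|_*D(f,f)^{1/2}\le C_L\sqrt{K(h)}\,\|F\|_*^2 .\tag{6.4}$$

*Terms with $z\notin W_s$.* Such a point lies in a spoiled cube $Q$ of some level $k$. There are then a binary set $Y\subset Q\cap W$ and a depleted site in each $V_y$, $y\in Y$. These data can be chosen in at most $C_L^{2^k}$ ways. The set $X$ of chosen sites satisfies $|X|\ge3^{-d}2^k$.

Fix such an $X$, a site $x\in V_z$, and a slot $i\in x$. Let $I$ consist of one uniformly chosen slot from each site of $X$. If $X$ is depleted, then $I$ is frozen with probability at least $2^{-|X|}$. Choices with $i\in I$ contribute nothing, because $u_s$ vanishes on frozen slots.

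By (4.1) and $\sigma\le\varepsilon$, we have $\nu\le14\varepsilon$ on every $V_y$ with $y\in W$. By (3.1), $\gamma(1_X,1_X)\le3\varepsilon2^k$. Hence
$$\sum_{j\in I}\ \sum_{j'\in I\cup\{i\}}\langle s_{j'}^-s_j^+\rangle\le3\varepsilon2^k+28\varepsilon|X|\le C\varepsilon|X|.\tag{6.5}$$
In (4.4), write $s_i^-\prod_In_j=s_i^-\prod_Is_j^-\prod_Is_j^+$, and apply the first bound of Proposition 4.1. By (6.5) and the arithmetic–geometric mean inequality, the factors belonging to $j\in I$ have product at most $(C\varepsilon)^{|X|}$. The remaining factor belongs to $S^+(f)$. Integrating it and summing over $i\in x$, we get
$$\mathbf E[U_x;\ X\text{ depleted}]\le(C\varepsilon)^{|X|}D(f,1_X+\delta_x).$$

Put $F^{(k)}=\sum_{Q\text{ of level }k}F(Q)1_{Q\cap W}$. The definition of the norm gives $\|F^{(k)}\|_*\le2(2l^d)^k\|F\|_*$. Since $1_X+\delta_x\le2f_{1_{Q\cap W}}$, the terms with $z\notin W_s$ contribute to (6.3) at most
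$$\sum_{k=0}^N\big(C_L\varepsilon^{3^{-d}}\big)^{2^k}D(f,f_{F^{(k)}})\le\tfrac12K(h)\|F\|_*^2 .$$
Here we used Cauchy–Schwarz for $D$ and chose $\varepsilon$ small.

Together with (6.4), this gives $K\le C_L\sqrt K+K/2$. Therefore $K\le4C_L^2$. ∎

**Lemma 6.3.** *One can choose $b$ and $\beta_0$ so that, for all $S$ and all $\beta\ge\beta_0/S^2$, the bound $K(h)\le2K_0$ implies $\sigma(h)\le\varepsilon$.*

*Proof.* Since $h\le q$, we have $\kappa(f_F)\le C_Lq^2\|F\|_*^2$. By (2.5),
$$\sigma(h)\le\frac{2K_0}{\beta q^2}+\frac{C_L\sqrt{K_0}}q .$$
This is at most $\varepsilon$ when $\beta_0$ is large and $q\ge q_0$, where $q_0$ does not depend on $b$.

Finitely many values $q<q_0$ remain. Choose $m\ge2$ with $48dK_0m^{-1/2}\le\varepsilon$. For $x\in V_z$ and $z\in W$, we have $D(x,x)\le3K_0$. The cube of level $k_0$ containing $z$ is not defective. So for large $b$ and $\beta_0$, Corollary 5.3 applies at $x$, translated to the corner of that cube. Lemma 4.4 then gives $\sigma(h)\le24d\,m^{-1/2}K(h)\le\varepsilon$. ∎

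*Proof of Theorem 6.1.* By Lemmas 6.2 and 6.3, the continuous function $K$ takes no value in $(K_0,2K_0]$, and $K(q)\le K_0$. Hence $K\le K_0$ and $\sigma\le\varepsilon$ throughout $[q2^{-N},q]$. In particular $\nu\le14\varepsilon$ on every $V_z$ with $z\in W$.

Such a set $V_z$ contains all vertices of $B_z$ that lie in an infinite cluster. At every site, $\langle S_x^3\rangle=S(1-2\nu_x)\ge0$. By (6.2), for $x\in[0,Ll^N)^d$,
$$\mathbb E\langle S_x^3\rangle\ge S(1-28\varepsilon)\big(\theta(p)-\eta/2\big)\ge S(\theta(p)-\eta).$$
Sum over $x$, integrate in $h$, and let $N\to\infty$. This proves (6.1). The upper bound on $m^*$ was noted in Section 1.2. ∎

### 6.3 Classical spins

**Corollary 6.4.** *The classical model satisfies $\theta(p)-\eta\le m^*(\beta)\le\theta(p)$ for $\beta\ge\beta_0$. For $d\ge3$, the critical concentration equals $p_c$ for classical spins and for every quantum spin.*

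*Proof.* By Lieb's theorem [Li], $(2S+1)^{-|\Lambda|}\operatorname{Tr}e^{-\beta H_\Lambda}$ lies between the normalized classical partition functions with spin lengths $S$ and $S+1$. Apply (6.1) at inverse temperature $\beta/S^2$ and field $Sh$, and let $S\to\infty$. The classical pressure then satisfies $P(\beta,h)-P(\beta,0)\ge h(\theta(p)-\eta)$ for $0\le h\le2$. The last assertion follows because $\theta(p)>0$ for $p>p_c$ and $\theta(p)=0$ for $p<p_c$. ∎

## 7. Towards the phase boundary

Our lower bound on the Curie temperature depends on the block size $L$, so it says little about the approach to $p_c$. Spin-wave theory suggests that the relevant quantity is the effective conductivity of the cluster.

**Problem 7.1.** Determine whether the Curie temperature is comparable, as $p\downarrow p_c$, to $S^2$ times the conductance of a box whose side is the percolation correlation length.

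**Problem 7.2.** For $d=3$ and fixed $S$, prove or disprove that $S\theta(p)-m^*(\beta)$ is asymptotic to the critical density of the ideal magnon gas on the infinite cluster.
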